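\documentclass[a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\EQ}{\mathbb{E}_{\mathbb{Q}}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ga}{\mathrm{G}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}
\title{Large gap asymptotics at the edge of Wigner matrices}
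\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the large gap asymptotics of the Airy point process hold for $N\times N$ Wigner matrices with sub-Gaussian entries. For gaps of size $r\le N^{c}$ on any number of intervals, the gap probability is asymptotic to that of the limiting process. In particular, the $\theta$-function oscillations and the multiplicative constant are universal. We also treat the whole range $1\ll r\ll N^{2/3}$. There the leading term of the Airy asymptotics is an upper bound for all entry distributions. It is attained if the entries have regular densities, and for all distributions if $o(r^{3/2})$ eigenvalues are allowed in the gaps.
\end{abstract}

\section{Introduction}

The largest eigenvalues of a Hermitian random matrix with independent entries converge to the Airy point process \cite{Sosh,TaoVu,EYY}. This is a statement about events of fixed probability. Large gaps are extremely rare events, and the limit theorem does not say whether their asymptotics are shared by the matrices themselves. This paper shows that they are.

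Let $\beta\in\{1,2\}$ and let $X$ be an $N\times N$ matrix, real symmetric if $\beta=1$ and complex Hermitian if $\beta=2$. Its \emph{coordinates} $\xi_e$ are the diagonal entries together with the entries above the diagonal ($\beta=1$) or their real and imaginary parts ($\beta=2$). We call $H=N^{-1/2}X$ a \emph{Wigner matrix} if the coordinates are independent and centered, the off-diagonal ones have variance $1/\beta$, the diagonal ones have a common variance, and
\[
\E\, e^{\xi_e^2/K^2}\le 2
\]
for a fixed constant $K$. The laws may depend on $e$ and $N$. The GOE and GUE have Gaussian coordinates and diagonal variance $2/\beta$; we mark them by a superscript $\Ga$.

Let $\lambda_1\ge\dots\ge\lambda_N$ be the eigenvalues of $H$. For $B\subset\R$, put
\[
\zeta_j=N^{2/3}(\lambda_j-2),\qquad \cN(B)=\#\{j:\zeta_j\in B\},\qquad P_N(B)=\PP(\cN(B)=0).
\]
Throughout, $J$ is a fixed finite union of open intervals with disjoint closures, and $J$ is bounded from below. For fixed $r$, $P_N(rJ)$ converges to the gap probability $F_\beta(rJ)$ of the Airy$_\beta$ point process. For $\beta=2$ this is the Airy kernel determinant $\det(1-\mathcal K^{\mathrm{Ai}}\chi_{rJ})$.

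The behavior of $F_\beta(rJ)$ for large $r$ has been studied in detail. For $J=(-1,\infty)$, the expansion was found by Tracy and Widom \cite{TW}, its constant term was established in \cite{DIK,BBD}, and for every $\beta$ one has \cite{RRV}
\begin{equation}\label{tail}
\log F_\beta((-r,\infty))=-\tfrac{\beta}{24}r^3+o(r^3).
\end{equation}
For $J=(x_3,x_2)\cup(x_1,\infty)$ with $x_3<x_2<x_1<0$, Blackstone, Charlier and Lenells \cite{BCL} proved that
\begin{equation}\label{BCL}
F_2(rJ)=\exp\Big(c_J r^3-\tfrac12\log r+\log\theta\big(\tfrac{\Omega}{2\pi}r^{3/2};\tau\big)+C_J+\bigO(r^{-1})\Big).
\end{equation}
Here $\theta(z;\tau)=\sum_{n\in\mathbb Z}e^{2\pi inz+\pi in^2\tau}$, and $c_J<0$, $\Omega>0$, $\tau\in i\R^+$ are the combinations of complete elliptic integrals given in \cite[Theorem 1.1]{BCL}. Krasovsky and Maroudas \cite{KM} obtained the expansion independently and determined $C_J$.

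At finite $N$, sharp results have relied on an explicit eigenvalue density or a tridiagonal model; see \cite{BAG,DM,MS,LR,WZ} and the summary in \cite{Bas}. Much less is known for Wigner matrices. Convergence rates such as \cite{SX} are additive, and the lower tail estimates of Erd\H os and Xu \cite{EX} concern polynomially small probabilities. Both are limited to $r=\bigO((\log N)^{1/3})$. For $r$ of order $N^{2/3}$, concentration of measure \cite{GZ} gives bounds $e^{-cN^2}$ without a sharp constant. The large deviation principles of \cite{GH,CDG} concern the upper tail of $\lambda_1$.

Our first result gives the gap probability up to a factor tending to $1$.

\begin{theorem}\label{thm1}
There is an absolute constant $c_*>0$ such that, for every Wigner matrix,
\[
P_N(rJ)=F_\beta(rJ)\big(1+\bigO(N^{-c_*})\big)\qquad\mbox{as }N\to\infty,
\]
uniformly for $1\le r\le N^{c_*}$. The implied constant depends only on $J$ and $K$.
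\end{theorem}

In particular, for every complex Wigner matrix and $1\le r\le N^{c_*}$, formula \eqref{BCL} holds with $P_N(rJ)$ on the left-hand side, with the same constant and the same error term.

Our second result covers all gaps which are small compared with the whole spectrum. To state it, set
\[
\psi(t)=t-1-\log t,\qquad \rho(x)=\tfrac1\pi\sqrt{|x|}\,\one_{x<0},\qquad T[x,y]=\frac{T(x)-T(y)}{x-y},
\]
with $\psi(0)=+\infty$, and define
\begin{equation}\label{defI}
\cE(T)=\iint\psi(T[x,y])\,\rho(x)\rho(y)\,dx\,dy,\qquad I(J)=\inf_T\cE(T).
\end{equation}
The infimum is over nondecreasing maps $T:(-\infty,0)\to\R\setminus J$ with $T(x)-x\to0$ as $x\to-\infty$. It is finite, as the choice $T(x)=\min(x,\frac{x-R}{2})$ with large $R$ shows.

\begin{theorem}\label{thm2}
Let $H$ be a Wigner matrix, and let $r=r_N\to\infty$ with $r=o(N^{2/3})$.
\begin{itemize}
\item[(a)] We have
\[
\lim_{\delta\downarrow0}\limsup_{N\to\infty}\Big|r^{-3}\log\PP\big(\cN(rJ)\le\delta r^{3/2}\big)+\tfrac\beta2I(J)\Big|=0.
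\]
In particular, $\log P_N(rJ)\le-\frac\beta2I(J)r^3+o(r^3)$.
\item[(b)] Suppose that each coordinate has a density $e^{-V_e}$, where $V_e\in C^2(\R)$ and $V_e''\le K_1$ for a fixed $K_1$. Then
\[
\log P_N(rJ)=-\tfrac\beta2I(J)r^3+o(r^3).
\]
\end{itemize}
Moreover, $r^{-3}\log F_\beta(rJ)\to-\frac\beta2I(J)$ as $r\to\infty$. Thus $I((-1,\infty))=\frac1{12}$, and $I(J)=-c_J$ in the setting of \eqref{BCL}.
\end{theorem}

Since the sequence $r_N$ is arbitrary, a diagonal argument gives a statement at speed $N^2$. The cubic law behind the third order phase transition of the Gaussian ensembles \cite{DM,MS} is universal, together with its coefficient.

\begin{corollary}
For every Wigner matrix,
\[
\limsup_{\eps\downarrow0}\limsup_{N\to\infty}\frac{\log\PP(\lambda_1\le2-\eps)}{\eps^3N^2}\le-\frac{\beta}{24}.
\]
Under the assumption of Theorem \ref{thm2}(b), equality holds, also with $\liminf$ in place of each $\limsup$.
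\end{corollary}

Both theorems rest on the following comparison of Laplace transforms. In it, $k$ is the order of the number of eigenvalues within distance $\eps$ of the edge, and the natural size of the deviations is $e^{-k^2}$.

\begin{theorem}\label{thm3}
There are $\alpha_0,C>0$ depending only on $K$ with the following property. Let $N\ge3$, $M\ge1$ and $\eps>0$ satisfy $M\sqrt\eps\le\alpha_0$ and $k:=N\eps^{3/2}\ge\log N$. Let $f:\R\to\R$ be smooth, with $\operatorname{supp}f'\subset[-1,1]$ and $|f^{(p)}|\le M$ for $1\le p\le 8$. Put $\Phi(H)=k\tr f(\frac{H-2}{\eps})$. Then
\[
\big|\log\E\, e^{\Phi(H)}-\log\E\, e^{\Phi(H^\Ga)}\big|\le CM^5k^2\eps^{1/4}.
\]
\end{theorem}

\begin{remark}
Theorems \ref{thm1}, \ref{thm2}(a) and \ref{thm3} need no smoothness and no matching of third or fourth moments. They apply, for example, to Bernoulli entries. The assumption of Theorem \ref{thm2}(b) holds for any sub-Gaussian law convolved with an arbitrarily small fixed Gaussian. Without it, we prove the lower bound for completely empty gaps only for $r\le N^{c_*}$. We have not optimized $c_*$.
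\end{remark}

\subsection{Outline of the proof}
Theorem \ref{thm3} is a Lindeberg argument, in the tradition of the comparison theorems of \cite{TaoVu,EYY}. The difference is that we work under the measure tilted by $e^{\Phi}$. This measure lives on events of probability as small as $e^{-cN^2}$, on which the local semicircle law gives no information. We observe that, given a minor, the remaining row is only weakly tilted: to first order, the tilt is a quadratic form of norm $\bigO(\sqrt\eps)$. This is special to the edge. It yields a local law under the tilted measure, and it shows that the gradient of $\Phi$ is spread over the entries.

For Theorem \ref{thm1}, we must also compare the Gaussian ensembles with their limit in relative error. We condition on the eigenvalues far from the edge, as in \cite{BEY}, and use Holley's monotone coupling \cite{Hol}.

For Theorem \ref{thm2}, the usual Coulomb gas estimates lose $\bigO(N\log N)$ in the exponent, which is too much. We use transport instead. The upper bound comes from the Pr\'ekopa--Leindler argument of Maurey \cite{Mau} and Bobkov--Ledoux \cite{BL}, and the lower bound from a change of variables on matrices. The functional \eqref{defI} is an edge version of the form of the logarithmic energy used in \cite{LP}.

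\subsection{Organization of the paper}
Section \ref{sec2} contains a differential identity for the Laplace transform. We estimate the resolvent under the tilted measure in Section \ref{sec3}, and integrate the identity in Section \ref{sec4}. Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{sec5} and \ref{sec6}. The standard estimates that we use are collected in Appendix \ref{app}.

\section{Differential identity for the Laplace transform}\label{sec2}
In Sections \ref{sec2}--\ref{sec4}, we work in the setting of Theorem \ref{thm3}, and $c,C$ depend only on $K$. We put
\[
\alpha=M\sqrt\eps,\qquad z_0=2+i\eps,\qquad f_\eps(\lambda)=f(\tfrac{\lambda-2}{\eps}).
\]
Thus $Mk=\alpha N\eps$. We take $\alpha_0$ small, which also forces $N$ to be large.

Let $N^{-1/2}Y$ be an independent GOE or GUE matrix, and let $H(s)=N^{-1/2}(X\cos s+Y\sin s)$ for $0\le s\le\frac\pi2$. Each $H(s)$ is a Wigner matrix, with $K$ replaced by a constant $C$. Fix $s$ and write $H=H(s)$. From now on, $\xi_e$ denotes a coordinate of $\sqrt NH(s)$ and $\dot\xi_e$ its derivative in $s$. The pairs $(\xi_e,\dot\xi_e)$ are independent and centered, and $\E\,\xi_e\dot\xi_e=0$ for off-diagonal $e$.

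Let $\Q$ be the probability measure proportional to $e^{\Phi(H)}\PP$. Let $\varphi_e(t)$ be the change of $\Phi$ when the coordinate $e$ goes from $0$ to $t$, the others being fixed. Differentiating and conditioning on the other coordinates gives
\begin{equation}\label{diffid}
\partial_s\log\E\, e^{\Phi(H(s))}=\sum_e\EQ R_e,\qquad
R_e=\frac{\E_e[\dot\xi_e\,\varphi_e'(\xi_e)e^{\varphi_e(\xi_e)}]}{\E_e[e^{\varphi_e(\xi_e)}]},
\end{equation}
where $\E_e$ integrates $(\xi_e,\dot\xi_e)$ with respect to its original law.

To express $\Phi$ through resolvents, we apply the Helffer--Sj\"ostrand formula to a compactly supported almost analytic extension of $f_\eps'$ of order $6$. It gives a complex measure $\omega$ on $\{|\operatorname{Re}z-2|\le\eps,\ 0<|\im z|\le\eps\}$ such that, with $\ell(z)=\eps/|\im z|$,
\begin{equation}\label{HS}
f_\eps'(\lambda)=\int\frac{d\omega(z)}{\lambda-z},\qquad\int d\omega=\int z\,d\omega=0,\qquad\int\ell^6\,d|\omega|\le CM.
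\end{equation}
On this set, $|\lambda-z_0|\le C\ell(z)|\lambda-z|$ for all real $\lambda$. By the spectral theorem, the resolvent $G$ of any Hermitian matrix therefore satisfies
\begin{equation}\label{move}
\|G(z)u\|\le C\ell\|G(z_0)u\|,\qquad |G_{ij}(z)-G_{ij}(z_0)|\le C\ell\sqrt{\im G_{ii}(z_0)\im G_{jj}(z_0)}.
\end{equation}
In the same way, the integral representation of a Herglotz function $w$, extended by $w(\bar z)=\overline{w(z)}$, gives
\begin{equation}\label{herg}
|w(z)-w(z_0)|\le C\ell\im w(z_0).
\end{equation}

\section{Resolvent estimates under the tilted measure}\label{sec3}
Let $H^{(i)}$ be $H$ with row and column $i$ removed. Let $h=N^{-1/2}v$ be the $i$-th column of $H$ without its diagonal entry. Define
\begin{gather*}
G=(H-z)^{-1},\qquad G^{(i)}=(H^{(i)}-z)^{-1},\qquad m=\tfrac1N\tr G,\qquad m^{(i)}=\tfrac1N\tr G^{(i)},\\
Z_i=h^*G^{(i)}h-m^{(i)}-H_{ii},\qquad w_i=z+m^{(i)}+Z_i.
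\end{gather*}
The function $w_i$ is Herglotz, and the Schur complement formulas read
\begin{equation}\label{schur}
G_{ii}=-\frac1{w_i},\qquad G_{ji}=-G_{ii}(G^{(i)}h)_j,\qquad G_{jj}=G^{(i)}_{jj}+G_{ii}(G^{(i)}h)_j(h^*G^{(i)})_j.
\end{equation}
They imply, for $\im z>0$,
\begin{equation}\label{mmi}
|m-m^{(i)}|=\frac{|(G^2)_{ii}|}{N|G_{ii}|}\le\frac{\im G_{ii}}{|G_{ii}|\,N\im z}\le\frac1{N\im z}.
\end{equation}
When no argument is indicated below, it is $z_0$. Our control parameters are
\[
\Psi=|1+m|+\alpha,\qquad\Psi_i=|1+m^{(i)}|+\alpha.
\]
Since $1/(N\eps)=\sqrt\eps/k$, we always have $\Psi/2\le\Psi_i\le2\Psi$.

\subsection{The law of one row}
\begin{lemma}\label{row}
Under $\Q$ and given $H^{(i)}$, the law of $(h,H_{ii})$ is proportional to $e^{D}$ times its original law, where $|D|\le CMk$ and
\[
D=v^*Av+D',\qquad A=\tfrac kNf_\eps'(H^{(i)}),\qquad |D'|\le CMk\big(\Psi_i^2+\min(|Z_i|^2,|Z_i|)\big).
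\]
Moreover, $\|A\|\le\alpha$ and $(A^2)_{jj}\le2\alpha^2\eps\im G^{(i)}_{jj}$.
\end{lemma}
\begin{proof}
We have $\det(H-z)=-w_i(z)\det(H^{(i)}-z)$. By \eqref{HS}, $\Phi(H)$ differs from $D=k\int\log w_i(z)\,d\omega$ by a function of $H^{(i)}$, and $v^*Av=k\int(w_i(z)-1)\,d\omega$. Applying \eqref{herg} to $\log w_i$ and to $w_i$, and using $\int d\omega=0$, we get $|D|\le CMk$ and $|v^*Av|\le CMk\im w_i$. So $|D'|\le CMk|w_i-1|$ if $|w_i-1|\ge\frac12$.

If $|w_i-1|<\frac12$, then \eqref{herg} bounds both $|w_i(z)-1|$ and $|\log w_i(z)|$ by $C\ell|w_i-1|$. Hence
\[
|\log w_i(z)-(w_i(z)-1)|\le C\ell^2|w_i-1|^2,
\]
by Taylor's formula if $|w_i(z)-1|\le\frac12$ and by the triangle inequality otherwise. So $|D'|\le CMk|w_i-1|^2$. The bound on $D'$ follows because $|w_i-1|\le\Psi_i+|Z_i|$. The bounds on $A$ follow from $|f'_\eps(\lambda)|\le M\eps^{-1}\one_{|\lambda-2|\le\eps}$.
\end{proof}

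\begin{lemma}\label{weak}
There is an event $\cA$ with $\Q(\cA)\ge1-N^{-100}$ on which $\Psi\le C\alpha^{1/4}$ and, for all $i\ne j$,
\begin{gather*}
|1+G_{ii}|+|G_{ij}|+\im G_{jj}^{(i)}+|H_{ii}|+|H_{ij}|\le C\Psi,\\
|Z_i|\le C\sqrt{\alpha\Psi},\qquad|m-m^{(i)}|\le C\alpha\Psi,\qquad\|v\|^2\le CN.
\end{gather*}
\end{lemma}
\begin{proof}
By Lemma \ref{row}, probabilities conditional on $H^{(i)}$ grow by at most a factor $e^{CMk}$ under the tilt. We apply (A1) with $t=C_1Mk$, where $C_1$ is large, and we recall that $k\ge\log N$. We do so for $z=2+i\eta$, with $\eta$ in a grid of mesh $N^{-5}$ in $[\eps,1]$ starting at $\eps$. We use $\|G^{(i)}(z)\|\le\eta^{-1}$ and $\sum_l|G^{(i)}_{jl}(z)|^2=\eta^{-1}\im G^{(i)}_{jj}(z)$. Outside an event of $\Q$-probability $N^{-100}$, this gives $\|v\|^2\le CN$, $\max_{i,j}|H_{ij}|\le C\alpha$, and
\begin{equation}\label{ld}
|Z_i(z)|\le C\sqrt{\alpha\im m^{(i)}(z)}+C\alpha,\qquad|(G^{(i)}h)_j|^2+|(h^*G^{(i)})_j|^2\le C\alpha\im G^{(i)}_{jj}.
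\end{equation}
By Lipschitz continuity, the first bound extends to all $\eta\in[\eps,1]$. Thus
\[
w_i(z)=z+m(z)+\bigO\big(\sqrt\alpha\,(1+|m(z)|)\big).
\]
If $|z+m(z)|=\frac1{10}$, then $|m(z)|\le3$, while $m=-\frac1N\sum_i1/w_i$ gives $|m(z)|\ge9$. So this value is never taken. Since $|z+m(z)|\ge1$ at $\eta=1$, we get $|z_0+m|>\frac1{10}$ by continuity, and therefore $|G_{ii}|\le20$.

Averaging $G_{ii}w_i=-1$ over $i$ gives
\begin{equation}\label{sce}
(1+m)^2=-i\eps m-\frac1N\sum_jG_{jj}\,(Z_j+m^{(j)}-m).
\end{equation}
Hence $\Psi\le C\alpha^{1/4}$. Next, \eqref{ld} gives $|Z_i|\le C\sqrt{\alpha\Psi}$, so $w_i=1+\bigO(\Psi)$ and $G_{ii}=-1+\bigO(\Psi)$. The last formula in \eqref{schur} and \eqref{ld} give $\im G^{(i)}_{jj}\le\im G_{jj}+C\alpha\im G^{(i)}_{jj}$, so $\im G^{(i)}_{jj}\le C\Psi$. The remaining bounds follow from \eqref{schur}, \eqref{ld} and \eqref{mmi}.
\end{proof}

We always have $\Psi\le CN$, and $\EQ(\|v\|^4+H_{ii}^4)\le CN^2$ because $|D|\le N$. By Cauchy--Schwarz, $\cA^c$ contributes $\bigO(N^{-10})$ to each expectation in the rest of this section. These errors are smaller than the stated bounds, and we omit them.

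\subsection{Entropy of one row}
Let $\cA_i=\{\Psi_i\le1,\ \max_j\im G^{(i)}_{jj}\le C\Psi_i\}$, with $C$ so large that $\cA\subset\cA_i$. This event depends only on $H^{(i)}$. Write $\E_i=\EQ[\,\cdot\mid H^{(i)}]$ and
\[
\vartheta(t)=\frac{|t|^3}{1+|t|},\qquad t\in\mathbb C.
\]
The function $\vartheta$ is convex, $|\nabla\vartheta|^2\le9\vartheta$, and $\vartheta(t+t')\le C(\vartheta(t)+|t'|^2)$.

\begin{lemma}\label{entropy}
On $\cA_i$ we have
\[
\|\E_iv\|^2\le CMk\Psi_i^2,\qquad|\E_iZ_i|\le C\sqrt\alpha\,\Psi_i^{3/2},\qquad
\E_i\sum_j\vartheta((Av)_j)\le C\alpha^2Mk\Psi_i^2+CN(\alpha^2\eps\Psi_i)^{3/2}.
\]
\end{lemma}
\begin{proof}
In this proof, $\E$ refers to the original law of the row. Let $\sigma^2=\Psi_i/(N\eps)$, so that $\sigma\le\Psi_i$. By (A1),
\[
\PP(|Z_i|>t)\le C\exp\big(-c\min(t^2/\sigma^2,\,N\eps t)\big).
\]
In particular, $\E|Z_i|^4\le C\sigma^4$, and $U=\min(|Z_i|^2,|Z_i|)$ satisfies $\E\, e^{cN\eps U}\le C$. For $\lambda=CMk=C\alpha N\eps$, it follows that
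\[
\log\E\, e^{\lambda U}\le\lambda\,\E[Ue^{\lambda U}]\le C\lambda\sigma^2.
\]
Hence $\log\E\, e^{4|D'|}\le CMk\Psi_i^2$. Also $\|A\|_{\rm HS}^2\le2\alpha^2N\eps\Psi_i\le2Mk\Psi_i^2$. We apply (A2) to $D-\tr A$, then Cauchy--Schwarz and (A1). The relative entropy of the tilted row satisfies
\[
\Ent\le\tfrac12\log\E\, e^{4(v^*Av-\tr A)}+\tfrac12\log\E\, e^{4D'}+2\E|D'|\le CMk\Psi_i^2.
\]
All three claims now follow from the entropy inequality in (A2). For the first, apply it to linear forms in $v$. For the second, apply it to $\pm\lambda\operatorname{Re}Z_i$ and $\pm\lambda\im Z_i$ with $\lambda=N\eps\sqrt{\alpha\Psi_i}$. These variables are centered, so their logarithmic exponential moments are at most $C\lambda^2\sigma^2$.

For the third, let $S(v)=\sum_j\vartheta((Av)_j)$. This function is convex and $\|\nabla S\|^2\le9\alpha^2S$. By (A3) and (A4), with $u$ a standard Gaussian vector,
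\[
\log\E\, e^{cS(v)/\alpha^2}\le\log\E\, e^{cS(Cu)/\alpha^2}\le\frac C{\alpha^2}\E\, S(Cu)\le\frac C{\alpha^2}\sum_j(A^2)_{jj}^{3/2}.
\]
We conclude with the entropy inequality for $cS/\alpha^2$ and Lemma \ref{row}.
\end{proof}

\begin{lemma}\label{moment}
We have $\EQ\Psi^4\le C\alpha^4$.
\end{lemma}
\begin{proof}
By \eqref{sce} and Lemma \ref{weak}, $(1+m)^2=\frac1N\sum_iZ_i+\bigO(\sqrt\alpha\,\Psi^{3/2})$ on $\cA$. Multiply by $(1+\bar m)^2$, and replace $m$ by $m^{(i)}$ in the $i$-th term. On $\cA$ this gives
\[
|1+m|^4=\frac1N\sum_iZ_i\big(1+\overline{m^{(i)}}\big)^2\one_{\cA_i}+\bigO(\sqrt\alpha\,\Psi^{7/2}).
\]
We condition the $i$-th term on $H^{(i)}$ and use Lemma \ref{entropy}. The result is $\EQ\Psi^4\le C\sqrt\alpha\,(\EQ\Psi^4)^{7/8}+C\alpha^4$, which proves the claim.
\end{proof}

\subsection{The gradient of $\Phi$}
\begin{proposition}\label{grad}
The matrix $\Gamma=kN^{-1/2}f_\eps'(H)$ satisfies
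\begin{equation}\label{gradbounds}
\sum_{i\ne j}\EQ|\Gamma_{ji}|^2\one_\cA\le\frac{CM^3k^2}{\sqrt\eps},\qquad
\sum_{i\ne j}\Big(\EQ\vartheta(\Gamma_{ji})\one_\cA+\big|\EQ\Gamma_{ji}\one_\cA\big|^2\Big)\le CM^5k^2\sqrt\eps.
\end{equation}
\end{proposition}
\begin{proof}
The first bound follows from $\tr\Gamma^2\le2M^2k^2\eps^{-1}\im m$ and Lemma \ref{moment}. For the second, \eqref{HS} and \eqref{schur} give
\[
(\Gamma_{ji})_{j\ne i}=Av+d_i,\qquad d_i=-\frac k{\sqrt N}\int\big(1+G_{ii}(z)\big)\,G^{(i)}(z)h\;d\omega(z).
\]
On $\cA$, \eqref{move} gives $|1+G_{ii}(z)|\le C\ell\Psi$ and $\|G^{(i)}(z)h\|^2\le C\ell^2\eps^{-1}\im w_i\le C\ell^2\Psi/\eps$. Therefore
\[
\sum_i\EQ\|d_i\|^2\one_\cA\le CM^2k^2\eps^{-1}\EQ\Psi^3\le CM^5k^2\sqrt\eps.
\]
In the terms containing $Av$, we replace $\one_\cA$ by $\one_{\cA_i}$. By Lemmas \ref{entropy} and \ref{moment} and $\|A\|\le\alpha$, they contribute at most
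\[
CN\alpha^4Mk+CN^2(\alpha^3\eps)^{3/2}\le CM^5k^2\sqrt\eps.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm3}}\label{sec4}
\subsection{Contribution of one coordinate}
Put $g_e=\varphi_e'(0)$ and $a=Mk\Psi/N=\alpha\eps\Psi$.

\begin{lemma}\label{single}
We always have $|R_e|\le CN$. On $\cA$, we have $R_e=\bigO(a+Na^2)$ for diagonal $e$. For an off-diagonal coordinate belonging to the entry $(i,j)$, we have on $\cA$
\begin{align}
R_e&=\frac{3g_e}{N}\,\E[\dot\xi_e\xi_e^2]+\bigO\Big(\vartheta(g_e)+a|g_e|+a^2+\frac{a\Psi}{\sqrt N}\Big),\label{Re}\\
g_e&=\tr(B\Gamma)+\bigO(a|\xi_e|),\label{ge}
\end{align}
where $B=\sqrt N\,\partial H/\partial\xi_e$. Thus $\tr(B\Gamma)$ equals $2\operatorname{Re}\Gamma_{ji}$ or $\pm2\im\Gamma_{ji}$.
\end{lemma}
\begin{proof}
We drop the index $e$. For all $t$, we have $|\varphi(t)|\le CMk$ by Lemma \ref{row}, and $|\varphi'(t)|\le2\alpha\sqrt N$. By (A2), the second moments of $\xi$ and $\dot\xi$ under the law tilted by $e^\varphi$ are at most
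\begin{equation}\label{second}
C\big(1+\log\E_e e^{2\varphi}-2\E_e\varphi\big).
\end{equation}
This is $\bigO(N)$, which proves $|R|\le CN$.

Assume from now on that $\cA$ holds. Let $\cG(t,z)$ be the block of the resolvent with indices in $\{i,j\}$ when the coordinate is set to $t$; here $i=j$ is allowed. Put $\cG=\cG(\xi,z_0)$ and $\Delta=(t-\xi)B/\sqrt N$. Then
\[
\cG(t,z_0)=(1+\cG\Delta)^{-1}\cG,\qquad\im\cG(t,z_0)=(1+\cG\Delta)^{-1}(\im\cG)(1+\Delta\cG^*)^{-1}.
\]
For $|t|\le\sqrt N/8$, Lemma \ref{weak} gives $\cG(t,z_0)=-1+\bigO(\Psi+|t|/\sqrt N)$ and $\im\cG(t,z_0)=\bigO(\Psi)$. By \eqref{move}, $\cG(t,z)=\cG(t,z_0)+\bigO(\ell\Psi)$. Since $\int d\omega=0$, we obtain for such $t$ and $1\le p\le4$
\begin{equation}\label{derivs}
\varphi^{(p)}(t)=\frac{(-1)^{p-1}(p-1)!\,k}{N^{p/2}}\int\tr\big(B\cG(t,z)\big)^p\,d\omega=\bigO(aN^{1-p/2}).
\end{equation}
The case $p=2$ proves \eqref{ge}. In the off-diagonal case, $B^3=B$ and $\tr B=0$. Expanding $\cG(0,z)=-1+\bigO(\ell\Psi)$ gives $\tr(B\cG(0,z))^3=3\tr B\cG(0,z)+\bigO(\ell^3\Psi^2)$, and hence
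\begin{equation}\label{third}
\varphi'''(0)=\frac{6g}N+\bigO\Big(\frac{a\Psi}{\sqrt N}\Big).
\end{equation}
Combining \eqref{derivs} with the global bounds for $|t|>\sqrt N/8$, we have for all $t$
\[
|\varphi(t)-gt|\le C\alpha t^2,\qquad|\varphi'(t)|\le|g|+C|t|.
\]
If $|g|>1$, then \eqref{second} is $\bigO(g^2)$, so $|R|\le Cg^2\le C\vartheta(g)$. Since $g^2\le CNa^2$, the lemma holds in this case.

Let $|g|\le1$. The range $|\xi|>\sqrt N/8$ contributes $\bigO(e^{-cN})$ to the numerator and denominator of $R$, which is negligible. The denominator is $1+\bigO(|g|+a)$, and it is at least $\frac12$ by Jensen's inequality. The numerator is $\E_e[\dot\xi\,(e^\varphi)'(\xi)]$. With $W(t)=(1+|t|)^3e^{|t|+Cat^2}$, \eqref{derivs} gives
\[
(e^\varphi)''(t)=\bigO\big((a+g^2)W(t)\big),\qquad(e^\varphi)'''(t)=\varphi'''(0)+\bigO\big((|g|^3+a|g|+a^2+a/N)W(t)\big).
\]
For diagonal $e$, we use the first estimate and $\E\dot\xi=0$. For off-diagonal $e$, we expand $(e^\varphi)'$ to second order and use $\E\dot\xi=\E\dot\xi\xi=0$. Together with \eqref{third} and $\Psi\ge N^{-1/2}$, this gives \eqref{Re}.
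\end{proof}

\subsection{Integration of the differential identity}
On $\cA$ we have $\sum_e\xi_e^2\le CN^2$, and Lemma \ref{moment} gives $N^2\EQ a^2\le CM^4k^2\eps$. By \eqref{ge}, the bounds \eqref{gradbounds} therefore hold with the off-diagonal $g_e$ in place of the $\Gamma_{ji}$. Summing over off-diagonal $e$ and using Cauchy--Schwarz, we find
\begin{align*}
\frac1N\sum_e|\EQ g_e\one_\cA|&\le CM^{5/2}k\eps^{1/4},&\sum_e\EQ(\vartheta(g_e)+a^2)\one_\cA&\le CM^5k^2\sqrt\eps,\\
\sum_e\EQ a|g_e|\one_\cA&\le CM^{7/2}k^2\eps^{1/4},&N^{3/2}\,\EQ a\Psi&\le CM^3k^{3/2}\eps^{1/4}.
\end{align*}
The diagonal coordinates contribute $\bigO(M^2k\sqrt\eps+M^4k^2\eps)$, and $\cA^c$ contributes $\bigO(N^{-97})$. So the derivative in \eqref{diffid} is $\bigO(M^5k^2\eps^{1/4})$, uniformly in $s$. Integration over $[0,\frac\pi2]$ proves Theorem \ref{thm3}.\qed

\section{Proof of Theorem \ref{thm1}}\label{sec5}
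For a finite union of intervals $B$, let $B^\delta$ be obtained by moving each finite endpoint outward by $\delta$ (inward if $\delta<0$). Constants may now depend on $J$.

In the Gaussian ensemble, the $\zeta_j$ have a density proportional to
\[
\prod_{a<b}(\zeta_a-\zeta_b)^\beta\prod_a\exp\big(-\beta N^{1/3}\zeta_a-\tfrac\beta4N^{-1/3}\zeta_a^2\big).
\]
The rescaled semicircle density is $\rho_N(x)=\rho(x)(1+\frac14xN^{-2/3})_+^{1/2}$. Define $\gamma_j\in\operatorname{supp}\rho_N$ by $\int_{\gamma_j}^0\rho_N=j$, so that $|\gamma_j|\asymp j^{2/3}$. The rigidity event $\cR_\kappa$ is defined in (A5). Given $n$, the potential and the distant eigenvalues exert the force $\beta U$, where
\[
U(x)=\sum_{j>2n}\frac1{x-\zeta_j}-N^{1/3}-\tfrac12N^{-1/3}x.
\]

\begin{lemma}\label{force}
Let $N^{4\kappa}\le n\le N^{1/3}$, and suppose that the $\zeta_j$ with $j>2n$ satisfy the bounds of $\cR_\kappa$. For $\gamma_n-1\le x\le n^{2/3}$,
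\[
U(x)=U_n(x)+\bigO(N^\kappa n^{-2/3}+nN^{-2/3}),
\]
where $U_n(x)=\bigO(n^{1/3})$ is deterministic and independent of $N$.
\end{lemma}
\begin{proof}
We have $x-\gamma_j\ge cj^{2/3}$ for $j\ge2n$. Replacing the sum by $\int_{-\infty}^{\gamma_{2n}}\frac{\rho_N(t)}{x-t}dt$ therefore costs at most $CN^\kappa\sum_{j>2n}\hat\jmath^{-1/3}j^{-4/3}\le CN^\kappa n^{-2/3}$. The explicit Hilbert transform of the semicircle law turns the resulting expression into
\[
-\sqrt{x_+(1+\tfrac14xN^{-2/3})}-\mathrm{p.v.}\!\int_{\gamma_{2n}}^0\frac{\rho_N(t)}{x-t}\,dt.
\]
Let $U_n$ be this expression at $N=\infty$. It is $\bigO(n^{1/3})$ by scaling. For $j\le2n$,
\begin{equation}\label{gamma}
\gamma_j=-(\tfrac{3\pi}2j)^{2/3}+\bigO(j^{4/3}N^{-2/3}),
\end{equation}
and $\rho_N-\rho$ has Lipschitz constant $\bigO(n^{1/3}N^{-2/3})$ on $[\gamma_{2n},\infty)$. So the expression differs from $U_n$ by $\bigO(nN^{-2/3})$.
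\end{proof}

\begin{proposition}\label{couple}
There is an absolute $c_1>0$ such that, for large $N$ and every $N'\ge N$, the Gaussian ensembles of sizes $N$ and $N'$ can be coupled as follows. With probability at least $1-\exp(-N^{c_1})$, we have $|\zeta_j-\zeta_j'|\le CN^{-1/10}$ for all $j\le N^{1/3}$, and all other points lie below $-N^{1/5}$.
\end{proposition}
\begin{proof}
By gluing couplings along $N,2N,4N,\dots$, it suffices to treat $N'\le2N$. Let $n=\lfloor N^{1/3}\rfloor$, $L=n^{2/3}$, $\kappa=\frac1{200}$ and $\delta=N^{-1/10}$. In both ensembles, we condition on the points with index $j>n$ and on the largest point being at most $L$. By (A5), we may assume that the latter event occurs and that the fixed points satisfy the bounds of $\cR_\kappa$. By \eqref{gamma}, $|\zeta_j-\zeta'_j|\le\delta/2$ for $n<j\le2n$.

The conditional density of the first $n$ points on $\zeta_{n+1}<\zeta_n<\dots<\zeta_1<L$ is proportional to $\prod_{a<b\le n}(\zeta_a-\zeta_b)^\beta\prod_{a\le n}e^{\beta W(\zeta_a)}$, where
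\[
W'(x)=\sum_{n<j\le2n}\frac1{x-\zeta_j}+U(x).
\]
Let $\tilde W,\tilde U$ refer to the second ensemble. Since $\tilde U$ is decreasing, Lemma \ref{force} gives, for $\zeta_{n+1}<x\le L-\delta$,
\begin{equation}\label{forces}
\tilde W'(x+\delta)-W'(x)\le-c\delta n^{-1/3}+C(N^\kappa n^{-2/3}+nN^{-2/3})\le0.
\end{equation}
The same holds with the two ensembles exchanged.

Run the single-site Gibbs samplers of both conditional laws from a common initial configuration. At each step, update the same index $a$ in both, using the same quantile. We claim that the inequalities $\zeta'_b-\delta\le\zeta_b$, $b\le n$, are preserved. Both endpoints of the interval allowed for $\zeta_a'-\delta$ lie to the left of the corresponding endpoints for $\zeta_a$. On the common part, the logarithmic derivative of the density of $\zeta'_a-\delta$ is at most that of $\zeta_a$. This follows from \eqref{forces} and the monotonicity of $y\mapsto1/(x-y)$ on each side of $x$. So the quantiles are ordered, which proves the claim. By symmetry, $\zeta_b-\delta\le\zeta'_b$ is preserved as well.

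The two densities are positive and continuous on open convex sets, so each sampler converges in law to its target. Any limit point of the joint laws is the required coupling.
\end{proof}

\begin{lemma}\label{cont}
Let $\sigma=10^{-3}$, $\kappa=\sigma/20$ and $\delta=N^{-\sigma}$. For large $N$ and $1\le r\le N^\kappa$,
\[
P^\Ga_N((rJ)^{-\delta})\le(1+N^{-\sigma/2})P_N^\Ga((rJ)^\delta)+\exp(-N^{c_\kappa}).
\]
\end{lemma}
\begin{proof}
Choose a diffeomorphism $T=\mathrm{id}+u$ which maps $\R\setminus(rJ)^{-\delta}$ onto $\R\setminus(rJ)^\delta$, with $|u|+|u'|\le C\delta$ and $\operatorname{supp}u\subset[-Cr,Cr]$. Let $n=\lceil N^{4\kappa}\rceil$. On $\cR_\kappa$, $T$ fixes every $\zeta_j$ with $j>n$. When $T$ is applied to all points, the logarithm of the Jacobian times the ratio of densities is
\[
\sum_{a\le n}\log T'(\zeta_a)+\beta\sum_{a<b\le2n}\log T[\zeta_a,\zeta_b]+\beta\sum_{a\le n}\int_{\zeta_a}^{T(\zeta_a)}U(x)\,dx.
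\]
By Lemma \ref{force}, this is $\bigO(\delta n^2)=\bigO(N^{-3\sigma/5})$. A change of variables and (A5) finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We keep the notation of Lemma \ref{cont}, and put $p_\pm=P_N^\Ga((rJ)^{\pm\delta})$. Letting $N'\to\infty$ in Proposition \ref{couple} gives
\begin{equation}\label{sand1}
p_+-\exp(-N^{c_1})\le F_\beta(rJ)\le p_-+\exp(-N^{c_1}).
\end{equation}
Choose smooth $\chi_\pm$ with $\one_{(rJ)^{-\delta}}\le\chi_-\le\one_{rJ}\le\chi_+\le\one_{(rJ)^\delta}$ and $|\chi_\pm^{(p)}|\le C\delta^{-p}$ for $p\le8$. We apply Theorem \ref{thm3} with
\[
\eps=N^{\sigma-2/3},\qquad k=N^{3\sigma/2},\qquad f(x)=-\chi_\pm(N^\sigma x),\qquad M=CN^{16\sigma}.
\]
The error is $\bigO(N^{-1/13})$, and $\Phi=-k\sum_j\chi_\pm(\zeta_j)$. Since $\one_{\cN(B)=0}\le e^{-k\cN(B)}\le\one_{\cN(B)=0}+e^{-k}$ for every $B$, we obtain
\begin{equation}\label{sand2}
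(1-CN^{-1/13})p_+-e^{-k}\le P_N(rJ)\le(1+CN^{-1/13})(p_-+e^{-k}).
\end{equation}
Let $c_*=\frac14\min(\kappa,c_\kappa,c_1)$, where $c_\kappa$ is the constant for the Gaussian ensembles. By \eqref{tail}, $F_\beta(rJ)\ge e^{-Cr^3}\ge\exp(-CN^{3c_*})$ for $1\le r\le N^{c_*}$. The additive errors in \eqref{sand1}, \eqref{sand2} and Lemma \ref{cont} are $\bigO(\exp(-N^{4c_*}))$. Combining these three estimates proves the theorem.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec6}
In this section, $\eps=rN^{-2/3}\to0$, $k=r^{3/2}$ and $y_a=\zeta_a/r$. Until Subsection \ref{end}, we assume $r\ge N^{c_*/2}$, and we fix $\kappa>0$ with $N^{10\kappa}\le k$. On $\cR_\kappa$, we then have $y_1\to0$ and $y_{\lceil sk\rceil}\to\gamma(s):=-(\frac{3\pi}2s)^{2/3}$ for each $s>0$. The map $\gamma$ sends Lebesgue measure on $(0,\infty)$ to $\rho(x)dx$.

\subsection{The variational problem}
Call a map $T$ in \eqref{defI} \emph{regular} if it is the identity near $-\infty$, it is bounded above, $\inf T[x,y]>0$, and its range is at positive distance from $J$.

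\begin{lemma}\label{regular}
The infimum in \eqref{defI} can be restricted to regular maps. Consequently, $I(J^\delta)\to I(J)$ as $\delta\downarrow0$.
\end{lemma}
\begin{proof}
Let $T$ be admissible in \eqref{defI}, with $\cE(T)<\infty$. Take $\phi\in C_c^\infty(\R)$ equal to $-1$ near the left endpoints of $J$ and to $1$ near the finite right endpoints. For small $\delta$, the map $S=\mathrm{id}+\delta\phi$ is increasing and $S\circ T$ avoids $J^\delta$. For some $R$,
\[
|S[T(x),T(y)]-1|\le C\delta q(x,y),\qquad q(x,y)=\frac{\one_{\max(x,y)\ge-R}}{1+|x|+|y|}\in L^2(\rho\otimes\rho).
\]
We have $\psi(st)=\psi(s)+\psi(t)+(s-1)(t-1)$ and $q|t-1|\le q^2+C\psi(t)$. Hence $\cE(S\circ T)\le\cE(T)+\bigO(\delta)$.

Write $S\circ T=\mathrm{id}+u$, and set
\[
T_\eta=\mathrm{id}+(1-\eta)\operatorname{sign}(u)\min\big((|u|-\eta)_+,\eta^{-1}\big).
\]
This multiplies each difference quotient of $u$ by a factor in $[0,1-\eta]$. So $T_\eta[x,y]\ge\eta$ and $\cE(T_\eta)\le\cE(S\circ T)$. The function $u$ is bounded below, and $T_\eta\to S\circ T$ uniformly on sets where $u$ is bounded. If $u$ is unbounded, then $J$ is bounded, and $T_\eta>\sup J+1$ wherever $u$ is large. Thus $T_\eta$ is regular for small $\eta$.
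\end{proof}

\subsection{The lower bound}
\begin{proposition}\label{lower}
Under the assumption of Theorem \ref{thm2}(b), $\liminf k^{-2}\log P_N(rJ)\ge-\frac\beta2I(J)$.
\end{proposition}
\begin{proof}
Let $T$ be regular, and extend it by $T(x)=T(0-)+x$ for $x\ge0$. It jumps over components of $J$ at finitely many points $t_l<0$. On $\cR_\kappa$, the interval $[t_l,t_l+1/k]$ contains $\bigO(N^\kappa)$ of the $y_a$. Divide it into $\lceil N^{2\kappa}\rceil$ equal parts. One of these, say $I_l$, contains no $y_a$ with probability $1-o(1)$.

Subtract from $T$ its jumps at the $t_l$, mollify at scale $N^{-\kappa/2}$ with an even kernel, and restore the jumps smoothly inside the $I_l$. We get smooth maps $T_N=\mathrm{id}+u_N$ with the following properties.
\begin{itemize}
\item The $u_N$ are uniformly bounded and vanish on a fixed half-line $(-\infty,-R]$.
\item $T_N\to T$ at continuity points, and $T_N'\ge c$.
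\item $T_N'\le N^\kappa$ outside $\bigcup I_l$, and $T_N'\le CkN^{2\kappa}$ everywhere.
\item With probability $1-o(1)$, no $T_N(y_a)$ lies in $J$.
\end{itemize}

The map $H\mapsto2+\eps T_N(\frac{H-2}\eps)$ is a diffeomorphism of the space of matrices. Its differential has the eigenvalues $T_N'(y_a)$ and, with multiplicity $\beta$, $T_N[y_a,y_b]$ for $a<b$. In coordinates, write it as $\xi\mapsto\xi+d(\xi)$, so that $\|d\|^2\le N\eps^2\sum_au_N(y_a)^2$. Let $\PP'$ be the image of the law $\PP$ of $H$.

The bound $V_e''\le K_1$ implies $\E V_e'(\xi_e)^2\le K_1$, by integration by parts with a cutoff. So $\E[V_e'(\xi_e)d_e]=\E[\partial_ed_e]$, and
\begin{align}
\Ent(\PP'|\PP)&=\E\Big[\sum_e\big(V_e(\xi_e+d_e)-V_e(\xi_e)\big)-\log\det(1+\nabla d)\Big]\nonumber\\
&\le\E\Big[\sum_a\psi(T_N'(y_a))+\beta\sum_{a<b}\psi(T_N[y_a,y_b])+\tfrac{K_1}2\|d\|^2\Big].\label{entT}
\end{align}
The integrand is polynomially bounded in $N$, so we may restrict to $\cR_\kappa$. There $\|d\|^2\le CN\eps^2k=Ck^2\sqrt\eps$, and the first sum is $\bigO(kN^{3\kappa})$.

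To estimate the double sum, fix a large $R_1$ and a small $\eta$. The pairs with $y_b<-R_1$ contribute $\bigO(k^2R_1^{-1/2})$, because $\psi\le Cy_b^{-2}\one_{y_a>-R}$ for them. The other pairs have indices $\bigO(k)$, and we split them into three groups.
\begin{itemize}
\item[(i)] There are $\bigO(kN^{2\kappa})$ pairs with $b-a\le N^{2\kappa}$, and $[y_b,y_a]$ meets $\bigcup I_l$ for only $\bigO(N^{4\kappa})$ of them. They contribute $\bigO(kN^{6\kappa})=o(k^2)$.
\item[(ii)] If $N^{2\kappa}<b-a=p\le\eta k$, then $y_a-y_b\ge cp/k$. By monotonicity, the increments $T_N(y_a)-T_N(y_{a+p})$ sum over $a$ to $\bigO(p)$. Since $\psi(t)\le t+C$ for $t\ge c$, each $p$ contributes $\bigO(k)$, and the total is $\bigO(\eta k^2)$.
\item[(iii)] By bounded convergence, the pairs with $b-a>\eta k$ contribute at most $(\frac12\cE(T)+o(1))k^2$.
\end{itemize}
Letting $\eta\to0$ and then $R_1\to\infty$, we get $\Ent(\PP'|\PP)\le(\frac\beta2\cE(T)+o(1))k^2$ from \eqref{entT}. The gap event $E$ has $\PP'(E)\to1$, and (A2) gives $-\PP'(E)\log\PP(E)\le\Ent(\PP'|\PP)+\log2$. Lemma \ref{regular} finishes the proof.
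\end{proof}

\subsection{The upper bound for the Gaussian ensembles}
\begin{proposition}\label{upper}
If $\delta_N\to0$, then $\limsup k^{-2}\log\PP^\Ga\big(\cN(rJ^{-\delta_N})\le\delta_Nk\big)\le-\frac\beta2I(J)$.
\end{proposition}
\begin{proof}
\emph{Step 1: a transport inequality.} On $\{\lambda_1>\dots>\lambda_N\}$, the eigenvalue density is $e^{-\cH}$ with $\cH$ convex, and
\[
\mathcal D(\lambda',\lambda):=\cH(\lambda')-\cH(\lambda)-\nabla\cH(\lambda)\cdot(\lambda'-\lambda)=\frac{\beta N}4\|\lambda'-\lambda\|^2+\beta\sum_{a<b}\psi\Big(\frac{\lambda'_a-\lambda'_b}{\lambda_a-\lambda_b}\Big).
\]
Let $E,E'$ be compact subsets with $\mathcal D>d\ge0$ on $E'\times E$. We claim that
\begin{equation}\label{PL}
\PP^\Ga(E')\le\exp\big(-d\,\PP^\Ga(E)\big).
\end{equation}
Indeed, for small $t>0$, all $\lambda$ and all $\lambda'\in E'$,
\[
(1-t)\cH(\lambda)+t\cH(\lambda')-\cH((1-t)\lambda+t\lambda')\ge td\,\one_E(\lambda).
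\]
The Pr\'ekopa--Leindler inequality gives $\big(\E^\Ga\exp(\frac{td}{1-t}\one_E)\big)^{1-t}\,\PP^\Ga(E')^t\le1$, and \eqref{PL} follows from Jensen's inequality.

Suppose that the event in the proposition has probability at least $e^{-Lk^2}$ along a subsequence. We must show that $L\ge\frac\beta2I(J)$. By \eqref{PL} and inner regularity, there are $\lambda\in\cR_\kappa$ and $\lambda'$ in that event with
\begin{equation}\label{cost}
\mathcal D(\lambda',\lambda)\le(L+o(1))k^2.
\end{equation}

\emph{Step 2: decay of the displacement.} Let $u_a=y_a'-y_a$. Let $\langle\cdot\rangle_j$ denote the average over indices at most $8^jk$, for $0\le j\le j_*$, where $j_*$ is maximal with $8^{j_*}k\le N$. For such indices, $|y_a-y_b|\le C4^j$.

The function $\psi_0(t)=t^2/(1+|t|)$ is even and convex, and $\psi(1+t)\ge c\psi_0(t)$. By \eqref{cost} and Jensen's inequality, $\psi_0(c4^{-j}\langle|u_a-u_b|\rangle_j)\le C64^{-j}$. Hence
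\[
\langle|u_a-u_b|\rangle_j\le C2^{-j},\qquad|\langle u\rangle_j-\langle u\rangle_{j+1}|\le C2^{-j}.
\]
The quadratic term in \eqref{cost} gives $\langle|u|\rangle_{j_*}\le C\sqrt\eps\le C2^{-j_*}$. Summing over scales, we obtain $\langle|u|\rangle_j\le C2^{-j}$ for all $j\le j_*$.

\emph{Step 3: passage to the limit.} The monotone functions $s\mapsto y'_{\lceil sk\rceil}$ are bounded in $L^1$ on bounded intervals. By Helly's theorem, a subsequence converges almost everywhere to $T(\gamma(s))$, where $T=\mathrm{id}+u$ is nondecreasing and right-continuous. Since $J$ is open and $\delta_N\to0$, $T$ takes values in $\R\setminus J$. By Fatou's lemma,
\[
\tfrac\beta2\cE(T)\le L,\qquad\int_{-R}^0|u|\rho\le CR\quad(R\ge1).
\]
It remains to check that $u\to0$ at $-\infty$. Suppose that $|u(-R)|\ge\eta$ for some $\eta\in(0,1)$ and arbitrarily large $R$. By monotonicity of $T$, $|u|\ge\frac34\eta$ on an interval of length $\eta/4$ with endpoint $-R$. The set $\{y\in[-2R,-R]:|u(y)|\le\eta/2\}$ has $\rho$-mass at least $cR^{3/2}$. The product of these two sets contributes at least $c\,\eta R^{1/2}\cdot R^{3/2}\cdot(\eta/R)^2=c\eta^3$ to $\cE(T)$. For arbitrarily large $R$, this contradicts $\cE(T)<\infty$. So $T$ is admissible in \eqref{defI}, and $L\ge\frac\beta2I(J)$.
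\end{proof}

\subsection{Completion of the proof}\label{end}
We first remove the assumption $r\ge N^{c_*/2}$. Given a large $r$, let $N_0=\lceil r^{1/c_*}\rceil$. Propositions \ref{lower} and \ref{upper} and Theorem \ref{thm1} all apply to the Gaussian ensemble of size $N_0$. They give $r^{-3}\log F_\beta(rJ)\to-\frac\beta2I(J)$.

By passing to subsequences, it is enough to consider the case where $r<N^{c_*/2}$ for all $N$. Then Proposition \ref{lower} follows from this limit and Theorem \ref{thm1}. Proposition \ref{upper} passes from size $N_0$ to size $N$ by Proposition \ref{couple}, with $\delta_N$ replaced by $\delta_N+1/r$, because the coupling fails with probability at most $e^{-r^4}$. So both propositions hold whenever $1\ll r\ll N^{2/3}$.

Next, let $\chi$ be a fixed smooth function with compactly supported derivative, and let $L>0$ be fixed. Then
\begin{equation}\label{lap}
\log\E\, e^{-Lk\sum_a\chi(y_a)}=\log\E^\Ga e^{-Lk\sum_a\chi(y_a)}+o(k^2).
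\end{equation}
If $k\ge\log N$, this is Theorem \ref{thm3} at the scale $C\eps$, with bounded $M$. Otherwise we use the scale $C(\log N/N)^{2/3}$. Then $M$ is at most a power of $\log N$, and the error tends to $0$.

Fix a small $\eta>0$. Taking $\one_{J^{-\eta}}\le\chi\le\one_J$ in \eqref{lap}, we get
\[
\PP(\cN(rJ)\le\delta k)\le e^{L\delta k^2+o(k^2)}\Big(\PP^\Ga\big(\cN(rJ^{-\eta})\le\eta k\big)+e^{-L\eta k^2}\Big).
\]
We let $N\to\infty$, $\delta\to0$, $L\to\infty$ and $\eta\to0$, in this order. Proposition \ref{upper} and a diagonal argument give the upper bound in part (a).

Taking instead $\one_J\le\chi\le\one_{J^\eta}$, we get
\[
\PP(\cN(rJ)\le\delta k)+e^{-L\delta k^2}\ge e^{-o(k^2)}P_N^\Ga(rJ^\eta).
\]
For fixed $\delta$, we choose $L$ large and apply Proposition \ref{lower} to the Gaussian ensemble. Letting $\eta\to0$ and using Lemma \ref{regular} gives the lower bound in part (a). Part (b) follows from part (a) and Proposition \ref{lower}.\qed

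\appendix
\section{Standard estimates}\label{app}
Below, $v$ is a vector with independent centered sub-Gaussian real coordinates, normalized by $\E\, vv^*=1$. Constants depend on the sub-Gaussian bound.
\begin{itemize}
\item[(A1)] For a deterministic vector $b$, a deterministic matrix $B$ and $t>0$, with probability at least $1-Ce^{-t}$,
\[
|b^*v|\le C\sqrt t\,\|b\|,\qquad|v^*Bv-\tr B|\le C\big(\sqrt t\,\|B\|_{\rm HS}+t\|B\|\big).
\]
The second bound is the Hanson--Wright inequality \cite{RV}. In exponential form, $\log\E\, e^{\operatorname{Re}b^*v}\le C\|b\|^2$, and $\log\E\, e^{v^*Bv-\tr B}\le C\|B\|^2_{\rm HS}$ for Hermitian $B$ with $\|B\|\le c$.

\item[(A2)] Relative entropy satisfies $\E_\nu Y\le\Ent(\nu|\mu)+\log\E_\mu e^Y$. If $\nu$ is proportional to $e^D\mu$, the choice $Y=2D$ and Jensen's inequality give $\Ent(\nu|\mu)\le\log\E_\mu e^{2D}-2\E_\mu D$.

\item[(A3)] For convex $S$, $\E\, S(v)\le\E\, S(Cu)$, where $u$ is a standard Gaussian vector. By independence, it suffices to check this for one coordinate and the functions $(\pm x-t)_+$ with $t\ge0$. There it follows from the tail bound.

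\item[(A4)] If $S\ge0$ and $\|\nabla S\|^2\le bS$, then $\log\E\, e^{\lambda S(u)}\le2\lambda\E\, S(u)$ for $0\le\lambda\le1/b$; compare \cite{BG}. Indeed, call the left-hand side $\Lambda(\lambda)$. The Gaussian logarithmic Sobolev inequality gives $(\Lambda/\lambda)'\le\frac b2\Lambda'$, and we integrate.

\item[(A5)] Let $\hat\jmath=\min(j,N+1-j)$. For each $\kappa>0$ there is $c_\kappa>0$, depending also on $K$, such that for every Wigner matrix and large $N$ the event
\[
\cR_\kappa=\big\{|\zeta_j-\gamma_j|\le N^\kappa\hat\jmath^{-1/3}\mbox{ for all }j\big\}
\]
has probability at least $1-\exp(-N^{c_\kappa})$. This is the rigidity theorem \cite[Theorem 2.2]{EYY}, applied after normalizing the variances by a factor $1+\bigO(N^{-1})$. For the Gaussian ensembles, see also \cite[Theorem 2.4]{BEY}.
\end{itemize}

\end{document}
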